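\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bW}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\MB}{M_{\mathrm B}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gr}{Gr}
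\DeclareMathOperator{\tr}{tr}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\title[A Castelnuovo--de Franchis theorem in every rank]{Continuous families of local systems, a Castelnuovo--de Franchis theorem in every rank and the growth of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety and let $d(r)$ be the dimension of the moduli space of rank $r$ local systems on $X$. We prove that $d(r)$ is identically zero, or asymptotic to $ar$, or asymptotic to $cr^2$, for a positive constant $a$ or $c$. Thus the character varieties of a projective group never have intermediate growth.

This follows from a non-abelian Castelnuovo--de Franchis theorem. There is an explicit constant $C$, depending only on $X$, such that whenever a component of the moduli space of stable rank $r$ Higgs bundles with vanishing Chern classes has dimension $>Cr$, the spectral variety of its general member has a pencil of genus $\ge 2$. The pencil accounts for all but $Cr$ of the parameters. The linear order of this bound is optimal.

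\noindent{\em 2020 Mathematics Subject Classification:} 14D20, 14F35, 14C30, 14J29.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
A principle that goes back to Castelnuovo and de Franchis says that a variety whose line bundles have too many moduli is fibred. For instance, a surface without irrational pencils of genus $\ge2$ satisfies $p_g\ge 2q-3$. The same principle is behind the structure theory of cohomological support loci \cite{GL}, the higher dimensional inequality of \cite{PP}, and the results on paracanonical systems of Beauville \cite{Be} and of Mendes Lopes, Pardini and Pirola \cite{MPP}. All these works concern continuous families of objects of rank one. The purpose of this paper is to establish the principle in every rank.

Let $X$ be a smooth projective variety of dimension $n\ge2$, and set
$$\MB(X,r):=\Hom(\pi_1(X),\GL_r)/\!/\GL_r,\qquad d_X(r):=\dim \MB(X,r).$$
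Since $d_X(1)=2q(X)$, the numbers $d_X(r)$ are higher rank analogues of the irregularity. They grow linearly for an abelian variety and quadratically for a variety fibred over a curve of genus $\ge 2$, and they never grow faster than quadratically. Rapinchuk \cite{Ra} has asked which rates of growth occur for finitely generated groups. We answer this question for fundamental groups of smooth projective varieties (Theorem \ref{thm:growth} and Corollary \ref{cor:three}).

We work with the moduli space $\MD(X,r)$ of semistable Higgs bundles with vanishing Chern classes, which is homeomorphic to $\MB(X,r)$. The eigenvalues of the Higgs field of $E\in\MD(X,r)$ form a reduced projective variety $Y\subset T^*X$, finite over $X$, called the {\em spectral variety} of $E$. It can be singular and reducible. We define its {\em irregularity} as $q(Y):=\frac12\dim \Gr^W_1H^1(Y,\Q)$. By a {\em pencil of genus $g$} on $Y$ we mean a continuous map $f\colon Y\to B$ onto a reduced projective curve, such that $f$ induces a morphism on a resolution of $Y$ and the geometric genera of the components of $B$ add up to $g$.

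Our first result is that such a pencil produces as many deformations as a smooth curve of genus $g$ would:

\begin{thm}\label{thm:deform}
Let $E\in \MD(X,r)$ be stable and assume that its spectral variety has a pencil of genus $g\ge 2$. Then for every $s\ge1$ the dimension of $\MD(X,rs)$ at $E^{\oplus s}$ is at least $(2g-2)s^2+2$.
\end{thm}

The deformations are obtained by twisting $E$ by local systems on the topological space $Y$. This operation makes sense whatever the singularities of $Y$ and the multiplicities of the eigenvalues (cf.\ Proposition \ref{prop:twist}).
\medskip

The main point is to show that pencils exist. Fix a very ample divisor $L$ on $X$ and set
$$\delta:=(K_X+(n+2)L)^2\cdot L^{n-2}.$$

\begin{thm}\label{thm:cdf}
Let $Z$ be an irreducible component of $\MD(X,r)$ that contains a stable point, and let $Y$ be the spectral variety of a general $E\in Z$. Then:
\begin{enumerate}
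\item $\dim Z=2q(Y)$;
\item if $\dim Z>(10\delta+2)r$, then $Y$ has a pencil $f\colon Y\to B$ of genus
$$g\ge q(Y)-(5\delta+1)r,$$
such that every component of $B$ has geometric genus $\ge 2$.
\end{enumerate}
\end{thm}

The threshold in (ii) cannot be replaced by a function that is $o(r)$ (Example \ref{ex:sharp}).

Factorization theorems obtained from spectral varieties have a long history. A non-rigid Zariski dense representation in $\mathrm{SL}_2$ comes, projectively, from an orbifold curve (\cite{Si1}, \cite{CS}). In higher rank, the results of Zuo \cite{Zu} and Katzarkov \cite{Ka} give factorizations through varieties whose dimension is bounded in terms of the rank, so they give no information when $X$ is fixed and $r$ is large. Our starting point is the description by Donagi and Markman \cite{DM} of spectral varieties as Lagrangian subvarieties of $T^*X$, whose deformations in the smooth case are given by holomorphic $1$-forms. Statement (i) shows that the resulting count of parameters holds with no smoothness assumption. For the geometry of spectral data in higher dimension see also \cite{CN} and \cite{HLM}.

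For (ii) we intersect $Y$ with a nearby spectral variety. After cutting down to a surface, B\'ezout's theorem shows that the $1$-forms that arise have $O(r^2)$ simple zeros. We then show that a space of $1$-forms with at most $N$ simple zeros comes from a curve, up to codimension $O(\sqrt N)$ (Proposition \ref{prop:zeros}). The square root is essential. The classical inequality $p_g\ge2q-3$, whose equality case for $q\ge 6$ has recently been settled in \cite{DL}, would only give a threshold quadratic in $r$.
\medskip

Theorems \ref{thm:deform} and \ref{thm:cdf} combine to give our main result:

\begin{thm}\label{thm:growth}
The limit $c(X):=\lim_{r\to\infty}d_X(r)/r^2$ exists, and for every $r\ge1$
$$d_X(r)\le c(X)\,r^2+(10\delta+4)\,r.$$
\end{thm}

In particular, if $d_X(r)>(10\delta+4)r$ for a single value of $r$, then $d_X$ grows quadratically. We also obtain:

\begin{cor}\label{cor:three}
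For a smooth projective variety $X$ exactly one of the following holds:
\begin{enumerate}
\item[(a)] $d_X(r)=0$ for every $r$;
\item[(b)] $d_X(r)/r$ has a finite positive limit;
\item[(c)] $d_X(r)/r^2$ has a finite positive limit.
\end{enumerate}
\end{cor}

All three cases occur (Example \ref{ex:three}).
\bigskip

{\bf Notation and conventions:} The ground field is $\C$. Moduli spaces carry their reduced structure, and sheaves and cohomology are taken in the classical topology. A {\em resolution} of a reduced variety is the disjoint union of resolutions of its irreducible components. A space $U$ of holomorphic $1$-forms is {\em isotropic} if $\alpha\wedge\beta=0$ for all $\alpha,\beta\in U$. For a holomorphic $2$-form $\psi$ on a smooth projective surface we write $\|\psi\|^2:=\int\psi\wedge\bar\psi$. A Higgs bundle $(E,\theta)$ is usually denoted by $E$, and $p\colon T^*X\to X$ is the projection.

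\section{Preliminaries}\label{sec:prelim}

This section collects the known results that we need.

\subsection{One-forms and pencils}
A {\em fibration} is a surjective morphism with connected fibers. If $f\colon W\to B$ is a fibration from a smooth projective variety to a smooth curve, then a holomorphic $1$-form whose restriction to one smooth fiber vanishes lies in $f^*H^0(K_B)$. Fibrations are detected by the following result (see \cite{Ca}):

\begin{thm}[Castelnuovo--de Franchis]\label{thm:classical}
Let $W$ be a smooth connected projective variety and let $U\subset H^0(\Omega^1_W)$ be isotropic of dimension $\ge2$. Then there is a fibration $f\colon W\to B$ onto a smooth curve such that $U\subset f^*H^0(K_B)$.
\end{thm}

The next statement is the standard combination of two theorems of Bogomolov \cite{Bo} (cf.\ \cite{Mi}).

\begin{thm}[Bogomolov]\label{thm:bogomolov}
Let $S$ be a smooth projective surface and let $\cF\subset\Omega^1_S$ be a locally free subsheaf of rank $2$ with nef determinant. Then $c_1(\cF)^2\le4c_2(\cF)$.
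\end{thm}
\begin{proof}
Otherwise, by the instability theorem, $\cF$ contains a line bundle $A$ such that $2A-c_1(\cF)$ is big. Then $A$ is big, whereas a line bundle contained in $\Omega^1_S$ has Iitaka dimension $\le1$.
\end{proof}

Let $Y$ be a reduced projective variety and $\nu\colon\wt Y\to Y$ a resolution. Choose a smooth projective variety $Y'$, possibly disconnected, that maps onto $\wt Y\times_Y\wt Y$, and let $p_1,p_2\colon Y'\to \wt Y$ be the two projections. We set
$$H(Y):=\ker\big(p_1^*-p_2^*\colon H^1(\wt Y,\Q)\to H^1(Y',\Q)\big).$$
By \cite[Prop.~8.2.5]{De}, the Hodge structure $H(Y)$ is the image of $H^1(Y,\Q)$ and is isomorphic to $\Gr^W_1H^1(Y,\Q)$. So $q(Y)$ is the dimension of
$$H^{1,0}(Y)=\{\beta\in H^0(\Omega^1_{\wt Y})\ |\ p_1^*\beta=p_2^*\beta\}.$$

\subsection{Higgs bundles}
A Higgs bundle $(E,\theta)$ of rank $r$ is the direct image of a coherent sheaf $\cE$ on $T^*X$ which is finite over $X$. The spectral variety $Y$ is the support of $\cE$. Its points over $x\in X$ are the covectors $\lambda_1,\dots,\lambda_r$, not necessarily distinct, defined by
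\begin{equation}\label{eq:char}
\det(z-\theta_x(e))=\prod_{i=1}^r(z-\lambda_i(e)),\qquad e\in T_xX.
\end{equation}
Since $E$ is torsion free, every irreducible component $Y_j$ of $Y$ dominates $X$. If $r_j$ is the degree of $Y_j\to X$, then $\sum r_j\le r$. If $E$ is stable, then $Y$ is connected. The coefficients of the polynomial \eqref{eq:char} define the {\em Hitchin map}
$$h\colon \MD(X,r)\to\bigoplus_{i=1}^rH^0(X,\mathrm{Sym}^i\Omega^1_X),$$
and $Y$ depends only on $h(E)$.

First order deformations of $E$ are parametrized by the first hypercohomology group $\bT_E$ of the complex $(\End E\otimes\Omega_X^\bullet,\mathrm{ad}\,\theta)$. If $\cZ\subset\End E$ is the sheaf of endomorphisms commuting with $\theta$, then the edge map $H^1(X,\cZ)\to\bT_E$ is injective.

\begin{thm}[Simpson]\label{thm:simpson}
Let $X$ be a smooth projective variety. Then:
\begin{enumerate}
\item $\MD(X,r)$ is quasi-projective and $h$ is proper;
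\item there is a homeomorphism $\MD(X,r)\to\MB(X,r)$, and the analytic germs at corresponding points are isomorphic;
\item if $F\in \MD(X,r)$ is polystable, then the base of its semiuniversal deformation is the germ at $0$ of an $\Aut(F)$-invariant cone $Q\subset\bT_F$, and the classifying map identifies the germ of $Q/\!/\Aut(F)$ at $0$ with the germ of $\MD(X,r)$ at $F$.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite{Si2}: \S6 and Thm.~6.11 for (i), Thms.~7.18 and 10.6 for (ii), and \S10 for (iii).
\end{proof}

The following consequence rests on an argument that is familiar in the case of curves.

\begin{cor}\label{cor:half}
Let $Z$ be an irreducible component of $\MD(X,r)$. Every fiber of $h|_Z$ has dimension $\le\frac12\dim Z$. In particular, $\dim h(Z)\ge\frac12\dim Z$.
\end{cor}
\begin{proof}
The irreducible components of a reduced variety are the closures of the connected components of its smooth locus. So by Theorem \ref{thm:simpson} (ii), $Z$ is homeomorphic to a component of $\MB(X,r)$ of the same dimension. That component is affine, hence $H^i(Z,\Q)=0$ for $i>\dim Z$ (\cite[Thm.~3.1.13]{La}). A fiber of $h|_Z$ is projective. If it has dimension $k$, then the $k$-th power of an ample class is nonzero in $H^{2k}(Z,\Q)$, so $2k\le\dim Z$.
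\end{proof}

\section{Proof of Theorem \ref{thm:deform}}\label{sec:deform}

Let $E$ be a stable Higgs bundle with spectral variety $Y$, and let $\nu\colon\wt Y\to Y$ be a resolution. For a local system $\bW$ of rank $s$ on $Y$ we define
$$E_{\bW}:=p_*(\cE\otimes_{\C}\bW).$$
The theorem depends on the following properties of this construction.

\begin{prop}\label{prop:twist}
In the above situation:
\begin{enumerate}
\item $E_\bW$ is a Higgs bundle with the same characteristic polynomial as $E^{\oplus s}$, and it varies holomorphically with the monodromy of $\bW$;
\item there is a linear map $\kappa\colon H^1(Y,\C)\to\bT_E$ such that the Kodaira--Spencer map of $\bW\mapsto E_\bW$ at the trivial local system is
$$\kappa\otimes \mathrm{id}\colon H^1(Y,\C)\otimes\gl_s\to\bT_E\otimes\gl_s=\bT_{E^{\oplus s}};$$
\item if $\kappa(u)=0$, then the $(0,1)$-part of $\nu^*u$ vanishes.
\end{enumerate}
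\end{prop}

We postpone its proof. The bundles $E_\bW$ might be strictly semistable, so we need a way to count their moduli.

\begin{lem}\label{lem:count}
Let $F\in\MD(X,m)$ be polystable. Consider a holomorphic deformation of $F$ over a smooth germ $(W,0)$, with Kodaira--Spencer map $\rho\colon T_0W\to\bT_F$. Assume that $P_1,\dots,P_k$ are homogeneous $\Aut(F)$-invariant polynomials on $\bT_F$ such that the $P_i\circ\rho$ are algebraically independent. Then the classifying map $W\to\MD(X,m)$ has generic rank $\ge k$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:simpson} (iii), the deformation is induced by a map $\phi\colon W\to Q\subset\bT_F$ with differential $\rho$ at $0$, and the $P_i\circ\phi$ are pull-backs of holomorphic functions on the germ of $\MD(X,m)$. In local coordinates, the lowest order term of $P_i\circ\phi$ is $P_i\circ\rho$. Hence the lowest order term of $\bigwedge_id(P_i\circ\phi)$ is $\bigwedge_id(P_i\circ\rho)$, which is nonzero.
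\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:deform}]
Let $f\colon Y\to B$ be the pencil and let $\wt B$ be the normalization of $B$. The connected curve $B$ is homotopy equivalent to a wedge of the components of $\wt B$ and of some circles. Fill each of these components with a handlebody and collapse the circles. This gives a surjection of $\pi_1(B)$ onto the free group $F_g$, such that $N:=H^1(F_g,\C)\subset H^1(B,\C)$ maps isomorphically onto the complexification of a Lagrangian subspace of $H^1(\wt B,\mathbb R)$.

A holomorphic form $\beta$ with class in this complexification satisfies $\int\beta\wedge\bar\beta=0$, so it vanishes. Thus $N$ injects into $H^1(\OO_{\wt B})$. Every component of $\wt B$ is dominated by a component of $\wt Y$, hence $N$ also injects into $H^1(\OO_{\wt Y})$. By Proposition \ref{prop:twist} (iii), $\kappa\circ f^*$ is injective on $N$.

Now let $\bW$ vary among the local systems pulled back from $F_g$. They are parametrized by the smooth variety $\Hom(F_g,\GL_s)=\GL_s^g$. We obtain a deformation of $E^{\oplus s}$ whose Kodaira--Spencer map is the injection $N\otimes\gl_s\to\bT_E\otimes\gl_s$.

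Since $E$ is stable, $\Aut(E^{\oplus s})=\GL_s$, and it acts by conjugation on the factor $\gl_s$. So every invariant polynomial on $N\otimes\gl_s$ extends to an invariant polynomial on $\bT_E\otimes\gl_s$. For $g\ge2$ the ring of invariants of $g$ matrices of size $s$ has dimension $(g-1)s^2+1$. By Lemma \ref{lem:count} and Proposition \ref{prop:twist} (i), the Hitchin fiber has an irreducible component through $E^{\oplus s}$ of at least this dimension. By Corollary \ref{cor:half}, a component of $\MD(X,rs)$ that contains it has dimension $\ge(2g-2)s^2+2$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:twist}]
(i) The space $Y$ is locally contractible and finite over $X$. Hence every point of $X$ has a neighbourhood $D$ whose preimage in $Y$ is a disjoint union of open sets on which all local systems of $Y$ are trivial. A choice of trivializations gives an isomorphism of Higgs bundles $E_\bW|_D\cong E^{\oplus s}|_D$. The transition functions are the images of those of $\bW$ under the homomorphism of sheaves of algebras
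$$p_*\C_Y\otimes\End(\C^s)\to\cZ\otimes\End(\C^s)$$
given by the action of locally constant functions on $\cE$. They are holomorphic in the monodromy of $\bW$.
\smallskip

(ii) By this description of the transition functions, we can take for $\kappa$ the composition
$$H^1(Y,\C)=H^1(X,p_*\C_Y)\to H^1(X,\cZ)\hookrightarrow\bT_E.$$

(iii) Set $\pi:=p\circ\nu$. Let $X^\circ\subset X$ be a dense Zariski open set over which $Y$ is \'etale and $\nu$ is an isomorphism. Locally on $X^\circ$, the bundle $E$ is the direct sum of its generalized eigenbundles, one for each sheet of $Y$, and a local section $\varphi$ of $\cZ$ preserves them. On each sheet, let $\tau(\varphi)$ be the trace of $\varphi$ on the corresponding summand divided by the rank of that summand.

The values of $\tau(\varphi)$ are averages of eigenvalues of $\varphi$, so they are locally bounded also near $X\setminus X^\circ$. By Riemann's extension theorem we get a $\C$-linear map of sheaves $\tau\colon\cZ\to\pi_*\OO_{\wt Y}$. Its composition with $p_*\C_Y\to\cZ$ is the pull-back of functions. Therefore the map $H^1(Y,\C)\to H^1(\OO_{\wt Y})$, which sends $u$ to the $(0,1)$-part of $\nu^*u$, factors through $H^1(X,\cZ)$. Since $H^1(X,\cZ)$ injects into $\bT_E$, the claim follows.
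\end{proof}

\section{Families of spectral varieties}\label{sec:families}

\subsection{Proof of Theorem \ref{thm:cdf}}
Let $T\subset h(Z)$ be a smooth dense open subset and let $\cY\subset T\times T^*X$ be the reduced variety whose fiber over $t$, as a set, is the spectral variety $Y_t$. Choose a resolution $\wt\cY\to\cY$ and a projective surjection $\cY'\to\wt\cY\times_\cY\wt\cY$ with $\cY'$ smooth. After shrinking $T$ we may assume that:
\begin{itemize}
\item $\wt\cY$ and $\cY'$ are smooth and projective over $T$, and $\wt Y_t\to Y_t$ is a resolution for every $t$;
\item there is a Zariski open set $O\subset T\times X$, meeting every $\{t\}\times X$, over which $\cY$ is \'etale and $\wt\cY\to\cY$ is an isomorphism.
\end{itemize}
We take $E\in Z$ stable, not lying on any other component, and such that $h(E)\in T$. We choose coordinates $t$ on a small ball of $T$ centered at $0:=h(E)$, and we drop the index $t$ when $t=0$. Over this ball the components $\wt Y_j$ of $\wt Y$ move in smooth families $\wt Y_{j,t}$. Locally over $O$, each sheet of $Y_t$ is the graph of a $1$-form $\lambda(t)$ on $X$ that depends holomorphically on $t$.

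\begin{lem}\label{lem:forms}
There is an injective linear map $T_0T\to H^{1,0}(Y)$, $v\mapsto\beta_v$, such that on each sheet over $O$ one has $\beta_v=\partial_v\lambda$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the pull-back to $\wt\cY$ of the Liouville form of $T^*X$. Holomorphic forms on a smooth projective variety are closed, so $d\Lambda$ restricts to zero on $\wt Y$. Hence, if $\tilde v$ is a local holomorphic lift of $v$, the form $(\iota_{\tilde v}d\Lambda)|_{\wt Y}$ does not depend on the lift. This defines a global holomorphic form $\beta_v$ on $\wt Y$.

The same construction applies to $\cY'$, and it commutes with pull-back by maps over $T\times T^*X$. Thus $p_1^*\beta_v=p_2^*\beta_v$, that is, $\beta_v\in H^{1,0}(Y)$.

On a sheet over $O$ we have $\Lambda=\lambda(t)$, hence $\beta_v=\partial_v\lambda$. If $\beta_v=0$, then by \eqref{eq:char} the characteristic polynomial has zero derivative in the direction $v$. Since $T$ is a subvariety of the space of characteristic polynomials, $v=0$.
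\end{proof}

Let $V\subset H^{1,0}(Y)$ be the space of the forms $\beta_v$, and let $V_j$ be its image in $H^0(\Omega^1_{\wt Y_j})$. Let $S\subset X$ be the intersection of $n-2$ general members of $|L|$, and let $S_j$ be its preimage in $\wt Y_j$. By Bertini's theorem $S_j$ is a smooth connected surface. It is cut out by nef and big divisors, so by Kawamata--Viehweg vanishing $H^i(\OO_{\wt Y_j})\to H^i(\OO_{S_j})$ is injective for $i\le2$. By conjugation,
\begin{equation}\label{eq:lefschetz}
H^0(\Omega^i_{\wt Y_j})\to H^0(\Omega^i_{S_j})\quad\text{is injective for } i=1,2.
\end{equation}
The next lemma is where the rank enters the estimates.

\begin{lem}\label{lem:bezout}
There is a dense Zariski open subset of $S_j$ in which no form of $V_j|_{S_j}$ has more than $\delta^2r_j^2$ simple zeros.
\end{lem}
\begin{proof}
The surface $S$ passes through a general point of $X$ with a general tangent plane. So there is a dense open set $S^\circ\subset S$, with $\{0\}\times S^\circ\subset O$, over which distinct points of $Y$ have distinct images in $T^*S$. We show that the preimage of $S^\circ$ has the required property.

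For small $t$, the preimage of $S$ in $\wt Y_{j,t}$ is again a smooth connected surface. Its image $\Sigma_t\subset T^*S$ is an irreducible projective surface. Near any given point of $S^\circ$, and for $t$ small, $\Sigma_t$ is the disjoint union of the graphs of the $r_j$ forms $\lambda(t)|_S$.

The divisor $M:=K_X+(n+2)L$ is very ample (\cite[Ex.~1.8.23]{La}). Since $T_S\cong\Omega^1_S(-K_S)$, the bundle $T_S(M)\cong\Omega^1_S(4L)$ is globally generated. Therefore the sections $H^0(\OO_S(M))\oplus H^0(T_S(M))$ of the pull-back of $M$ embed $T^*S$ in a projective space, and $\Sigma_t$ has degree $r_jM^2\cdot S=\delta r_j$ there. By B\'ezout's theorem in the form \cite[Ex.~8.4.2]{Fu}, the set $\Sigma_0\cap\Sigma_t$ has at most $\delta^2r_j^2$ irreducible components.

Let $y_1,\dots,y_m$ be simple zeros of $\beta_v|_{S_j}$ lying over $S^\circ$. On the sheet through $y_i$ the form
$$\varepsilon^{-1}\big(\lambda(\varepsilon v)-\lambda(0)\big)|_S$$
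is holomorphic in $\varepsilon$ and equals $\beta_v$ for $\varepsilon=0$. So for small $\varepsilon\ne0$ it has a simple zero close to $y_i$. These zeros give $m$ distinct isolated points of $\Sigma_0\cap\Sigma_{\varepsilon v}$, hence $m\le\delta^2r_j^2$.
\end{proof}

To use this bound we need two results on $1$-forms on an arbitrary surface. In the first one, the proof splits according to whether there is an isotropic subspace of half the dimension; the same threshold appears in \cite{Be} and \cite[Thm.~1.3]{MPP}. The idea of choosing an extremal inner product and then estimating a rank by traces is borrowed from the scaling arguments of \cite{Fo}, \cite{Gu} and \cite{BDWY}.

\begin{lem}\label{lem:wedge}
Let $S$ be a smooth projective surface, let $V\subset H^0(\Omega^1_S)$ be a subspace, and let $w$ be the rank of $\bigwedge^2V\to H^0(K_S)$. Then $V$ has an isotropic subspace of codimension $\le2\sqrt w$.
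\end{lem}
\begin{proof}
Set $m:=\dim V$ and let $U\subset V$ be isotropic of maximal dimension $b$. The statement is clear for $m\le2$, so we assume $m\ge3$.
\smallskip

{\em Case $2b\ge m$.} Then $b\ge 2$. By Theorem \ref{thm:classical} and maximality, $U=V\cap f^*H^0(K_B)$ for a fibration $f\colon S\to B$. Let $\alpha_1,\dots,\alpha_{m-b}$ be a basis of a complement of $U$. The restrictions of the $\alpha_i$ to a smooth fiber are independent. A relation $\sum f^*\beta_i\wedge\alpha_i=0$ gives $\sum\beta_i(y)\,\alpha_i|_{f^{-1}(y)}=0$ for general $y\in B$, so all the $\beta_i$ vanish. Hence $w\ge b(m-b)\ge(m-b)^2$.
\smallskip

{\em Case $2b<m$.} We show that $m\le2\sqrt w$. Given a Hermitian product on $V$ with orthonormal basis $\alpha_1,\dots,\alpha_m$, set
$$\omega:=i\sum_k\alpha_k\wedge\bar\alpha_k,\qquad \Phi:=\frac12\int_S\omega^2=\sum_{k<l}\|\alpha_k\wedge\alpha_l\|^2>0.$$

We claim that $\Phi$ attains a minimum among the products that induce the same norm on $\det V$ as a fixed reference product. Such a product has an orthonormal basis $\sqrt{t_k}\,e_k$, where the $e_k$ are orthonormal for the reference product, $t_1\ge\dots\ge t_m>0$ and $\prod t_k=1$. Then
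$$\Phi=\sum_{k<l}t_kt_l\|e_k\wedge e_l\|^2.$$
It is enough to exclude a sequence with $\Phi$ bounded and $t_1\to\infty$. We may assume that each $e_k$ converges to some $e_k^\infty$. Let $I:=\{k\ |\ e_1^\infty\wedge e_k^\infty=0\}$. The $e_k^\infty$ with $k\in I$ span an isotropic subspace, so $|I|\le b$. For $k\notin I$ we have $t_k=O(t_1^{-1})$. Thus $1=\prod t_k=O(t_1^{2b-m})$, which is absurd. This proves the claim.

Fix a minimizing product $\langle\,,\rangle$. For a traceless Hermitian matrix $P$, differentiate $\Phi$ along the path $\omega_\varepsilon=i\sum(e^{\varepsilon P})_{kl}\,\alpha_k\wedge\bar\alpha_l$. We find that the Hermitian matrix $(\int\omega\wedge i\alpha_k\wedge\bar\alpha_l)$ is scalar. Its trace is $2\Phi$, so
$$\int\omega\wedge iu\wedge\bar u=\frac{2\Phi}m\quad\text{for every unit vector } u\in V.$$
For orthonormal $u,u'\in V$, consider the closed real $(1,1)$-form $\eta:=iu\wedge\bar u+iu'\wedge\bar u'$. We have $\int\eta^2=2\|u\wedge u'\|^2$ and $\int\eta\wedge\omega=4\Phi/m$. The Hodge index inequality $\int\eta^2\cdot\int\omega^2\le(\int\eta\wedge\omega)^2$ becomes
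\begin{equation}\label{eq:index}
\|u\wedge u'\|^2\le\frac{4\Phi}{m^2}.
\end{equation}

Let $G$ be the semipositive operator on $\bigwedge^2V$ defined by $\langle G\xi,\xi\rangle=\|\xi\|^2$. It has rank $w$ and trace $\Phi$. Let $x\in S$ be a point at which $V$ generates $\Omega^1_S$. Choose an orthonormal basis $u_x,u'_x$ of the orthogonal complement of the space of forms vanishing at $x$, and set $\xi_x:=u_x\wedge u_x'\in\bigwedge^2V$. At the point $x$, any $\xi\in\bigwedge^2V$ takes the same value as $\langle\xi,\xi_x\rangle\xi_x$, and $\omega^2/2$ takes the same value as $\xi_x\wedge\bar\xi_x$. Therefore
$$\langle G\xi,\xi\rangle=\int_S|\langle\xi,\xi_x\rangle|^2\,\frac{\omega^2}2.$$
In other words, $G$ is the integral of the orthogonal projections onto the lines $\C\xi_x$. Using \eqref{eq:index} we obtain
$$\tr G^2=\int_S\langle G\xi_x,\xi_x\rangle\,\frac{\omega^2}2\le\frac{4\Phi^2}{m^2}.$$
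By the Cauchy--Schwarz inequality $\Phi^2=(\tr G)^2\le w\tr G^2$, hence $m^2\le4w$.
\end{proof}

\begin{prop}\label{prop:zeros}
Let $S$ be a smooth projective surface and let $V\subset H^0(\Omega^1_S)$ be a subspace. Assume that no form of $V$ has more than $N$ simple zeros in a given dense Zariski open set $S^\circ$. Then $V$ has an isotropic subspace of codimension $\le2\sqrt{4N+2}$.
\end{prop}
\begin{proof}
We may assume that $V$ is not isotropic. Then evaluation of forms defines a rational map $\gamma$ from $S$ to the Grassmannian of $2$-dimensional quotients of $V$. After blowing up $S$ and shrinking $S^\circ$, we may assume that $\gamma$ is a morphism and that $V$ generates $\Omega^1_S$ on $S^\circ$. The subsheaf $\cF\subset\Omega^1_S$ generated by $V$ is the pull-back of the universal quotient, so it is locally free of rank $2$.

A general element of $V$, regarded as a section of $\cF$, has $c_2(\cF)$ zeros. They are simple and lie in $S^\circ$. Hence $c_2(\cF)\le N$, and $c_1(\cF)^2\le4N$ by Theorem \ref{thm:bogomolov}.

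In the Pl\"ucker embedding $\gamma(S)$ spans a $\pp^{w-1}$, with $w$ as in Lemma \ref{lem:wedge}. If $\gamma(S)$ is a surface, then
$$w-2\le\deg\gamma(S)\le c_1(\cF)^2\le4N,$$
and we conclude by Lemma \ref{lem:wedge}. If $\gamma(S)$ is a point, then $\dim V=2$ and there is nothing to prove. If $\gamma(S)$ is a curve, let $f\colon S\to B$ be the fibration given by the Stein factorization of $\gamma$. The forms of $V$ that vanish at a general point $x$ make up a subspace of codimension $2$, and they vanish along the whole fiber through $x$. So they come from $B$, and this subspace is isotropic.
\end{proof}

This will give pencils on the components of $\wt Y$. The last lemma assembles them into a pencil on $Y$.

\begin{lem}\label{lem:glue}
Let $Y$ be a reduced projective variety with $k$ irreducible components. For each $j$ let $f_j\colon\wt Y_j\to B_j$ be a fibration onto a smooth curve or a point, and let $k_0$ be the number of indices for which $B_j$ is a point. Set
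$$H:=H(Y)\cap\bigoplus_jf_j^*H^1(B_j,\Q).$$
If $\dim H^{1,0}>k-k_0$, then $Y$ has a pencil $Y\to B$ of genus $g\ge\dim H^{1,0}-(k-k_0)$, such that all components of $B$ have geometric genus $\ge2$.
\end{lem}
\begin{proof}
The Hodge substructure $H$ defines a quotient $A$ of $\prod_j\Alb(\wt Y_j)$ with $H^1(A,\Q)=H$. Choosing base points, we get a morphism $a\colon\wt Y\to A$. On $\wt Y_j$ it factors through $f_j$, so $\Gamma_j:=a(\wt Y_j)$ is a point or an irreducible curve. Write $\langle\Gamma_j\rangle$ for the abelian subvariety generated by $\Gamma_j-\Gamma_j$. Then $A=\sum_j\langle\Gamma_j\rangle$.

Since $H\subset H(Y)$, the map $a\circ p_1-a\circ p_2\colon Y'\to A$ has zero differential. So there is a finite set $R=-R\subset A$ such that
\begin{equation}\label{eq:shift}
\nu(y)=\nu(y')\quad\Longrightarrow\quad a(y)-a(y')\in R.
\end{equation}

Call $j$ {\em essential} if $\Gamma_j$ is a curve of geometric genus $\ge2$. Choose representatives $D_1,\dots,D_e$ of these curves up to translation. The group $G_\alpha$ of translations that preserve $D_\alpha$ acts freely on the normalization of $D_\alpha$, so it is finite. The curve $C_\alpha:=D_\alpha/G_\alpha\subset A/G_\alpha$ has geometric genus $g_\alpha\ge2$ by the Hurwitz formula. Moreover $g_\alpha\ge\dim\langle C_\alpha\rangle=\dim\langle D_\alpha\rangle$.

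Each inessential $\Gamma_j$ is a point or an elliptic curve, and at most $k-k_0$ of them are curves. Setting $g:=\sum g_\alpha$, we get
$$\dim H^{1,0}=\dim A\le g+k-k_0.$$
In particular $e\ge1$.

For essential $j$, translation onto the appropriate $D_\alpha$ followed by the quotient map gives a morphism $\phi_j\colon\Gamma_j\to C_\alpha$. It does not depend on the translation chosen. Let $P\subset\bigsqcup C_\alpha$ be a finite set that meets every $C_\alpha$ and contains the finite sets
$$\phi_j\big(\Gamma_j\cap(\Gamma_l+\sigma)\big),\qquad j\text{ essential},\quad \sigma\in R,\quad \Gamma_l+\sigma\ne\Gamma_j.$$
Let $B$ be the curve obtained from $\bigsqcup C_\alpha$ by identifying all the points of $P$ to one point $b_0$. Define a surjective morphism $\tilde f\colon\wt Y\to B$ as $\phi_j\circ a$ on $\wt Y_j$ if $j$ is essential, and as the constant $b_0$ otherwise.

Suppose that $y\in\wt Y_j$ and $y'\in\wt Y_l$ have the same image in $Y$. By \eqref{eq:shift}, $a(y)=a(y')+\sigma$ with $\sigma\in R$. If $\Gamma_j=\Gamma_l+\sigma$, then $\tilde f(y)=\tilde f(y')$ by construction. If not, then $\tilde f(y)=b_0=\tilde f(y')$ by the choice of $P$. So $\tilde f$ is constant on the fibers of the proper surjection $\nu$, and it descends to a continuous map $Y\to B$.
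\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:cdf}]
(i) Choose a subspace $N\subset H^1(Y,\C)$ that $\nu^*$ maps isomorphically onto $H^{0,1}(Y)$. Twist $E$ by the rank one local systems $\exp(u)$, $u\in N$. By Proposition \ref{prop:twist}, this deformation has constant characteristic polynomial and injective Kodaira--Spencer map. The group $\Aut(E)=\C^*$ acts trivially on $\bT_E$, and $Z$ is the only component through $E$. So by Lemma \ref{lem:count} the fiber of $h|_Z$ through $E$ has dimension $\ge q(Y)$. Corollary \ref{cor:half} and Lemma \ref{lem:forms} now give
$$q(Y)\le\tfrac12\dim Z\le\dim h(Z)=\dim V\le q(Y).$$
Hence $\dim Z=2q(Y)$ and $V=H^{1,0}(Y)$.
\medskip

(ii) By Lemma \ref{lem:bezout}, Proposition \ref{prop:zeros} and \eqref{eq:lefschetz}, each $V_j$ has an isotropic subspace $U_j$ of codimension at most
$$2\sqrt{4\delta^2r_j^2+2}\le5\delta r_j.$$
If $\dim U_j\ge2$, let $f_j\colon\wt Y_j\to B_j$ be the fibration given by Theorem \ref{thm:classical}. Otherwise replace $U_j$ by $0$, which increases its codimension by at most $1$, and let $B_j$ be a point.

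In the notation of Lemma \ref{lem:glue}, $H^{1,0}$ contains every $\beta\in V$ such that $\beta|_{\wt Y_j}\in U_j$ for all $j$. Since $\sum r_j\le r$, we have $\dim H^{1,0}\ge q(Y)-5\delta r-k_0$. Since $k\le r$, it follows that
$$\dim H^{1,0}-(k-k_0)\ge q(Y)-(5\delta+1)r.$$
The right hand side is positive by (i) and by the assumption on $\dim Z$. Lemma \ref{lem:glue} gives the required pencil.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}
The direct sum map
$$\MB(X,r)\times\MB(X,r')\to\MB(X,r+r')$$
has finite fibers. Hence $d_X$ is superadditive, and in particular non-decreasing. Set $c:=\liminf_m d_X(m)/m^2$. This number is finite, because $\pi_1(X)$ is finitely generated.

\begin{lem}\label{lem:stable}
If a component $Z$ of $\MD(X,r)$ contains a stable point, then $\dim Z\le cr^2+(10\delta+4)r$.
\end{lem}
\begin{proof}
We may assume $\dim Z>(10\delta+2)r$. By Theorem \ref{thm:cdf}, the spectral variety of a general $E\in Z$ has a pencil of genus $g\ge2$ with
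$$\dim Z\le2g+(10\delta+2)r.$$
By Theorem \ref{thm:deform}, for every $m\ge r$ we have
$$d_X(m)\ge d_X(r\lfloor m/r\rfloor)\ge(2g-2)\lfloor m/r\rfloor^2.$$
Dividing by $m^2$ and letting $m\to\infty$, we get $2g-2\le cr^2$. Therefore $\dim Z\le cr^2+2+(10\delta+2)r$.
\end{proof}

\begin{proof}[Conclusion of the proof of Thm.~\ref{thm:growth}]
Every point of $\MD(X,r)$ is a direct sum of stable Higgs bundles with vanishing Chern classes. So $\MD(X,r)$ is covered by the images of the products of the stable loci of the spaces $\MD(X,m_i)$, where $r=\sum m_i$ runs over the partitions of $r$. By Lemma \ref{lem:stable}, each product has dimension at most
$$\sum_i\big(cm_i^2+(10\delta+4)m_i\big)\le cr^2+(10\delta+4)r.$$
This bounds $d_X(r)$ as stated. It also gives $\limsup d_X(r)/r^2\le c$, so the limit exists and equals $c$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:three}]
Replacing $X$ by $X\times\pp^2$ if necessary, we may assume $\dim X\ge2$. If $c(X)>0$ we are in case (c). If $c(X)=0$, then $d_X(r)/r\le10\delta+4$ for all $r$. By superadditivity and Fekete's lemma, $d_X(r)/r$ converges to its supremum. We are in case (a) if this is zero, and in case (b) otherwise.
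\end{proof}

\section{Examples and open questions}\label{sec:examples}

We first illustrate Corollary \ref{cor:three}, and then test the sharpness of Theorems \ref{thm:deform} and \ref{thm:cdf}.

\begin{ex}\label{ex:three}
\underline{The three types of growth.}\\
A variety with finite fundamental group is of type (a). For an abelian variety of dimension $n$ one has $d_X(r)=2nr$, so it is of type (b).

Suppose that an \'etale cover of $X$ of degree $k$ has a fibration onto a curve of genus $b\ge2$. Pulling back representations from the curve and inducing them to $\pi_1(X)$ gives a map of character varieties with finite fibers. Hence $d_X(ks)\ge(2b-2)s^2+2$, and $X$ is of type (c).
\end{ex}

\begin{ex}\label{ex:product}
\underline{Equality in Theorem \ref{thm:deform}.}\\
Let $X=C\times\pp^1$, with $C$ a curve of genus $b\ge2$. A general $E\in\MD(X,r)$ has spectral variety $D\times\pp^1$, where $D$ is a smooth curve of genus $g=(b-1)r^2+1$. Here
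$$d_X(rs)=(2b-2)r^2s^2+2=(2g-2)s^2+2$$
for every $s$.
\end{ex}

\begin{ex}\label{ex:sharp}
\underline{Components of linear dimension without pencils.}\\
Let $C$ be a curve of genus $b\ge2$ and let $K$ be a K3 surface with a free involution. Let $\iota$ act on $C\times C\times K$ by exchanging the first two factors and by this involution on the third. The quotient $X$ is a smooth projective fourfold.

If $F$ is a stable Higgs bundle of rank $s$ and degree $0$ on $C$, then $F\boxtimes F$ descends to a stable Higgs bundle $E$ of rank $r=s^2$ on $X$. The map $F\mapsto E$ is injective, and by the K\"unneth formula $\bT_E=(\bT_F\oplus\bT_F)^\iota\cong\bT_F$. So these bundles are dense in a component $Z$ of $\MD(X,r)$, with
$$\dim Z=(2b-2)r+2.$$
For general $F$ the spectral curve $D$ is smooth, and the spectral variety of $E$ is $Y=(D\times D\times K)/\iota$. Its holomorphic $1$-forms are the forms $\mathrm{pr}_1^*\beta+\mathrm{pr}_2^*\beta$ with $\beta\in H^0(K_D)$. Thus $q(Y)=(b-1)r+1$, in agreement with Theorem \ref{thm:cdf} (i). Two independent forms of this kind have nonzero wedge product, so $Y$ has no pencil of genus $\ge2$. Hence the threshold in Theorem \ref{thm:cdf} (ii) has to grow linearly with $r$.
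\end{ex}

Our pencils live on spectral varieties, and we have not been able to relate them to pencils on \'etale covers of $X$. This is the first of two questions that we leave open.

\begin{qst}
Does $c(X)>0$ imply that some finite \'etale cover of $X$ has a fibration onto a curve of genus $\ge2$? Is $c(X)$ always rational?
\end{qst}

\begin{qst}
Does Corollary \ref{cor:three} hold for smooth quasi-projective varieties? The proof of Lemma \ref{lem:wedge} does not extend to logarithmic forms, because the integrals involved diverge.
\end{qst}

\end{document}
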